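\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\theoremstyle{definition}
\newtheorem{para}[lem]{}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[Torus actions that are not stably linearizable]{Affine four-space in positive characteristic has torus actions that are not stably linearizable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every positive characteristic, we construct hypersurfaces
$$Z=\{uv=q(a,b,w)\}\subset\A^5$$
which are isomorphic to $\A^4$ although $\{q=0\}\subset\A^3$ is a smooth surface of log general type. This surface is the fixed locus of a $\Gm$-action on $\A^4$. Neither this action nor its restriction to any nontrivial finite subgroup becomes linear after multiplication by a representation. We obtain infinitely many stable conjugacy classes in this way.
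\end{abstract}
\maketitle

\section*{Introduction}

The \emph{Linearization Problem}, raised by Kambayashi \cite{Kam79}, asks whether every action of a linearly reductive group $G$ on an affine space $\A^n$ is linear in suitable coordinates. The answer is positive for faithful actions of tori of dimension at least $n-1$ \cite{BB}, and for $\Gm$-actions on $\A^3_{\mathbb C}$ \cite{KKMR}. It is negative in general (see \cite{Kr} and the introduction of \cite{ADWW} for surveys).

There are three classical sources of counter-examples. Schwarz \cite{Sch} used nontrivial equivariant vector bundles over representations. Asanuma \cite{As94,As99} used non-rectifiable embeddings of affine spaces, and obtained in particular non-linearizable torus actions on $\A^4$ in positive characteristic. Finally, a variety $X\not\simeq\A^n$ with $X\times\A^1\simeq\A^{n+1}$ is the fixed locus of a non-linearizable $\Gm$-action on $\A^{n+1}$. Such varieties exist for $n=3$ in positive characteristic by Gupta \cite{Gu}, and for $n=4$ over $\mathbb C$ by the recent preprint \cite{OAI1}.

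In these three constructions, the obstruction disappears when variables are added. Equivariant vector bundles over representations are stably trivial \cite{BH}, embeddings of affine spaces are stably rectifiable, and the varieties $X$ above are stably affine spaces by definition. This leads to the stable form of the problem. Two $G$-varieties $Z$ and $Z'$ are \emph{stably conjugate} if $Z\times V$ and $Z'\times V'$ are equivariantly isomorphic for some representations $V$ and $V'$. We call $Z$ \emph{stably linearizable} if it is stably conjugate to a representation. Is every action of a torus, or of a cyclic group of order prime to the characteristic, on an affine space stably linearizable?

The fixed locus of a stably linearizable action is stably isomorphic to an affine space. Natural test cases are therefore the hypersurfaces $\{uv=q\}$ studied over $\mathbb C$ by Kaliman and Zaidenberg \cite{KZ}, on which $\Gm$ acts with fixed locus $\{q=0\}$. The difficulty is to make $\{uv=q\}$ an affine space while $\{q=0\}$ stays far from being one. We show that in positive characteristic this can be done already in dimension four.

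\begin{thm*}
Let $k$ be an algebraically closed field of characteristic $p>0$. There is a family of cardinality $|k|$ of faithful $\Gm$-actions on $\A^4_k$ such that the following holds for every nontrivial closed subgroup scheme $G\subset\Gm$.
\begin{enumerate}
\item[(a)] For each of these actions, the fixed locus of $G$ is a smooth surface of log general type, and the action of $G$ is not stably linearizable.
\item[(b)] No two of these actions have stably conjugate restrictions to $G$.
\end{enumerate}
\end{thm*}

\noindent In particular, for every $n\geq4$ and every $\ell\geq2$ prime to $p$, the space $\A^n_k$ has automorphisms of order $\ell$ that are not stably linearizable. Remark \ref{rem:explicit} gives an explicit $\Gm$-action over $\mathbb F_p$ that is not stably linearizable. Remark \ref{rem:complement} gives smooth hypersurfaces of $\A^4_k$ which are not affine spaces but have the same complement as a hyperplane. The construction needs non-rectifiable lines in the plane, so by the Abhyankar-Moh Theorem \cite{AM} it gives no information in characteristic zero.

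\section{Affine four-space as a suspension over a surface of log general type}

The proof compares two systems of equations for the same union of lines in $\A^3$. We first recall these lines, together with the device that allows one to change their equations. Unless otherwise stated, $k$ is algebraically closed of characteristic $p>0$.

\subsection{Segre-Nagata lines and their equations}

\begin{para}\label{p:line}
The following example goes back to Segre \cite{Se} and Nagata \cite{Na}. Fix an integer $r\geq2$ prime to $p$, and note that $(p-1)(r-1)\geq2$. In $k[a,b]$ and $k[s]$ respectively, put
\[
e=a^p-b^r,\quad F=e^p-b,\quad \sigma=a-e^r,\qquad\qquad \alpha(s)=s+s^{rp},\quad\beta(s)=s^{p^2}.
\]
The substitution $(a,b)=(\alpha(s),\beta(s))$ gives $e=s^p$, $F=0$ and $\sigma=s$. Conversely, modulo $F$ we have $\sigma^p=a^p-e^{rp}\equiv e$, hence $a\equiv\alpha(\sigma)$ and $b\equiv\beta(\sigma)$. Thus $k[a,b]/(F)\simeq k[s]$. Since $F(a+\mu,b)=F(a,b)+\mu^{p^2}$, the curves
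\[
C_\mu=\{F=\mu^{p^2}\}\subset\A^2,\qquad\mu\in k,
\]
are pairwise disjoint affine lines. We identify $C_\mu$ with ${\rm Spec}(k[s])$ by $s\mapsto(\alpha(s)+\mu,\beta(s))$. The polynomial $F$ is not a coordinate of $k[a,b]$, because neither of its partial degrees $p^2$ and $rp$ divides the other.
\end{para}

\begin{para}\label{p:rect}
A plane line becomes rectifiable in $\A^3$. This classical fact, which also underlies Asanuma's examples, holds simultaneously for finitely many of the $C_\mu$. Let $\Delta\subset k$ be a nonempty finite set, choose $t_\mu\in k$ for each $\mu\in\Delta$, and let $I\subset R=k[u,a,b]$ be the ideal of
\[
\Lambda=\bigsqcup_{\mu\in\Delta}\{t_\mu\}\times C_\mu\subset\A^3.
\]
By the Chinese Remainder Theorem, the map $k[a,b]\to R/I=\prod_{\mu}k[s]$ is surjective. Choose $\gamma\in k[a,b]$ restricting to $s-t_\mu$ on each $C_\mu$, and put
\[
z=u+\gamma,\qquad x=a-\alpha(z),\qquad y=b-\beta(z).
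\]
Then $R=k[z,a,b]=k[x,y,z]$. On the component of $\Lambda$ indexed by $\mu$, we have $(x,y,z)=(\mu,0,s)$. Therefore
\begin{equation}\label{eq:ideal}
I=(P(x),y),\qquad\text{where } P(x)=\prod_{\mu\in\Delta}(x-\mu).
\end{equation}
\end{para}

\begin{para}
If $g_1,g_2$ generate $I$ and $h\in R$, the hypersurface $\{g_1v+g_2w=h\}\subset\A^3\times\A^2$ restricts over $\A^3\setminus\Lambda$ to a $\Ga$-bundle with \v Cech cocycle $h/g_1g_2$. The idea of comparing varieties through $\Ga$-bundles over a common non-affine base is due to Danielewski \cite{Dan}; see \cite{DF} for bundles over the punctured plane. The next lemma rests on the usual transformation law of such cocycles under a change of generators.
\end{para}

\begin{lem}\label{lem:A4}
Let $g_1,g_2$ be generators of $I$. There is a polynomial $h\in k[a,b]$, restricting to a nonzero scalar multiple of $s$ on each $C_\mu$, $\mu\in\Delta$, such that
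\[
A=R[v,w]/(g_1v+g_2w-h)
\]
is a polynomial ring in four variables over $k$.
\end{lem}

\begin{proof}
Let $g=(g_1,g_2)^{\mathsf T}$ and $f=(P(x),y)^{\mathsf T}$. By \eqref{eq:ideal}, there are $2\times2$ matrices $M$ and $M'$ over $R$ with $f=Mg$ and $g=M'f$. The rows of $M'M-{\rm Id}$ are relations between $g_1$ and $g_2$. These two polynomials are coprime, since $I$ has height two. Hence
\begin{equation}\label{eq:koszul}
M'M={\rm Id}+\kappa\cdot(g_2,-g_1)
\end{equation}
for some column $\kappa\in R^2$. In particular $\delta=\det M$ is invertible modulo $I$, so it restricts to a nonzero constant on each component of $\Lambda$. Choose $h\in k[a,b]$ with $\delta h\equiv z$ modulo $I$, say
\[
\delta h=z+n_1P(x)+n_2y,\qquad n_1,n_2\in R.
\]
Then $h$ has the required restrictions.

Let $\xi=(-w,v)^{\mathsf T}\in A^2$, so that $\det(g,\xi)=h$, and define $v',w'\in A$ by $M\xi=(-w',v')^{\mathsf T}$. By \eqref{eq:koszul}, we have $M'M\xi=\xi-h\kappa$. So $v'$ and $w'$ generate $A$ over $R$. Moreover
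\[
P(x)v'+yw'=\det(Mg,M\xi)=\delta h,
\]
that is,
\[
z=P(x)(v'-n_1)+y(w'-n_2).
\]
The $k$-subalgebra of $A$ generated by the four elements $x$, $y$, $v'-n_1$, $w'-n_2$ thus contains $z$, hence $R$, hence $v'$ and $w'$. So it is equal to $A$. Since $\dim A=4$, these four elements are algebraically independent.
\end{proof}

\subsection{Proof of the Theorem}

\begin{para}\label{p:action}
Given a nonempty finite set $\Delta\subset k$, we let
\[
Q=Q_\Delta=\prod_{\mu\in\Delta}(F-\mu^{p^2})\in k[a,b].
\]
Take $t_\mu=0$ for all $\mu$ in \ref{p:rect}, so that $I=(u,Q)$. Lemma \ref{lem:A4} provides $h\in k[a,b]$ such that
\[
Z_\Delta=\{uv+Qw=h\}\simeq\A^4.
\]
The group $\Gm$ acts faithfully on $Z_\Delta$ by $\lambda\cdot(u,v,a,b,w)=(\lambda u,\lambda^{-1}v,a,b,w)$.

For a closed subgroup scheme $G\subset\Gm$, the ideal of the fixed locus is generated by the homogeneous functions of nontrivial $G$-weight. If $G$ is nontrivial, this ideal is $(u,v)$. So the fixed locus is the surface
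\[
T_\Delta=\{Qw=h\}\subset\A^3.
\]
\end{para}

\begin{para}\label{p:surface}
We record three properties of $T=T_\Delta$. The ideal $(Q,h)\subset k[a,b]$ defines the reduced set of points $o_\mu=\{s=0\}\in C_\mu$, $\mu\in\Delta$. So $T$ is irreducible, and $\OO(T)=k[a,b,h/Q]$ depends only on $\Delta$. The projection $T\to\A^2$ is an isomorphism over $\{Q\neq0\}$, and the rest of $T$ consists of one line $E_\mu$ over each point $o_\mu$.

First, $T$ is smooth: $Q$ and $h$ are local coordinates at $o_\mu$, so $Q$ and $w$ are \'etale coordinates on $T$ along $E_\mu$. Second, let
\[
\omega=da\wedge db.
\]
Near $o_\mu$, this form is a unit times $dQ\wedge dh$, and $dQ\wedge dh=Q\,dQ\wedge dw$ on $T$. Hence $\omega/Q$ is a regular, nowhere vanishing $2$-form on $T$. Third, $\OO(T)^*=k^*$. Indeed, a unit of $k[a,b,Q^{-1}]$ is a scalar multiple of $\prod(F-\mu^{p^2})^{n_\mu}$ for some integers $n_\mu$, and this function has order $n_\mu$ along $E_\mu$.
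\end{para}

\begin{para}\label{p:claim}
For a smooth affine surface $T$ and an integer $m\geq1$, let
\[
L_m(T)=H^0(\overline T,m(K_{\overline T}+\partial T)),
\]
where $\overline T$ is a smooth projective completion whose boundary $\partial T$ is a simple normal crossing divisor. In every characteristic, this finite dimensional space of $m$-canonical forms is independent of the completion, and a dominant separable morphism $T\to T'$ induces an injection $L_m(T')\to L_m(T)$ (see \cite{Kam80}). One has $L_m(\A^2)=0$.

From now on we let $m=2p+r$. The following statement will be proved in \ref{p:blowup}--\ref{p:forms}.
\begin{itemize}
\item[$(*)$] \emph{There is an integer $d_0\geq3$ such that, whenever $|\Delta|\geq d_0$, the space $L_m(T_\Delta)$ contains the forms}
\[
g\,F^j\,\frac{\omega^{\otimes m}}{Q_\Delta},\qquad g\in\{1,a,b\},\quad 0\leq j\leq|\Delta|-d_0.
\]
\end{itemize}
We first deduce the Theorem from it, considering only sets $\Delta$ with $|\Delta|\geq d_0$. By $(*)$, the ratios of elements of $L_m(T_\Delta)$ generate the function field $k(a,b)$. So $T_\Delta$ is of log general type. Furthermore,
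\begin{equation}\label{eq:growth}
\dim L_m(T_\Delta)\geq|\Delta|-d_0+1.
\end{equation}
\end{para}

\begin{para}\label{p:stable}
Suppose that $T\times\A^n\simeq T'\times\A^n$ for two smooth affine surfaces $T$ and $T'$. Let $\Phi:T\times\A^n\to T'$ be the resulting smooth morphism, and fix a point $t\in T$. The graph of a general linear map from the tangent space of $T$ at $t$ to $k^n$ is a complement to the kernel of $d\Phi$ at $(t,0)$. Since $T$ is affine, this linear map is the differential of a morphism $\iota:T\to\A^n$ with $\iota(t)=0$. Then $\varphi=\Phi\circ({\rm id},\iota):T\to T'$ is \'etale at $t$, hence dominant and separable. By symmetry, there is also a dominant separable morphism $\psi:T'\to T$. It follows that
\[
\dim L_m(T)=\dim L_m(T'),
\]
and that $\varphi^*$ and $\psi^*$ are bijective on these spaces.

Now let $G\subset\Gm$ be nontrivial. Fixed loci commute with products, and the fixed locus of a representation is a linear subspace. So if the $G$-variety $Z_\Delta$ were stably linearizable, we would have $T_\Delta\times\A^n\simeq\A^2\times\A^n$ for some $n$, whence $L_m(T_\Delta)=0$. This contradicts \eqref{eq:growth} and proves (a).
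\end{para}

\begin{para}\label{p:iso}
We turn to (b). If $Z_\Delta$ and $Z_{\Delta'}$ are stably conjugate $G$-varieties, then \ref{p:stable} applies to $T=T_\Delta$ and $T'=T_{\Delta'}$. We claim that $\varphi$ is an isomorphism. This is a case of Iitaka-Fujita cancellation \cite{IF}, for which we give an argument valid in characteristic $p$.

Since $\varphi^*$ and $\psi^*$ are bijective on $L_m$, and since ratios of elements of $L_m$ generate the function fields, $\varphi$ and $\psi$ are birational. Let $\chi=\psi\circ\varphi$, and define $J\in\OO(T)\setminus\{0\}$ by $\chi^*(\omega/Q)=J\omega/Q$. A nonzero form $\theta\in L_m(T)$ belongs to the image of $(\chi^i)^*$ for every $i$. It is therefore divisible by
\[
J\cdot(J\circ\chi)\cdots(J\circ\chi^{i-1})
\]
for every $i$. If $J$ were nonconstant, all these factors would be nonconstant, hence nonunits by \ref{p:surface}. The divisor of zeros of $\theta$ would then have at least $i$ components, counted with multiplicity, for every $i$. So $J$ is constant.

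Thus $\chi$ is \'etale and birational, hence an open immersion. An injective endomorphism of a variety is surjective \cite{Ax}, so $\chi$ is an automorphism. The same holds for $\varphi\circ\psi$, and the claim follows.
\end{para}

\begin{para}\label{p:count}
It now suffices to find $|k|$ pairwise non-isomorphic surfaces $T_\Delta$. By \eqref{eq:growth} there are infinitely many, which settles the case of a countable field. For uncountable $k$, the sets $\Delta$ of a fixed cardinality $d\geq d_0\geq3$ form $|k|$ classes under affine transformations of $k$. So it is enough to show that a given surface $T$ arises from at most countably many of these classes.

Let $\mathcal V(T)$ be the set of divisorial valuations of $k(T)$ along which some element of $L_m(T)$ has a pole. Fix a completion $\overline T$ as in \ref{p:claim}. On $\overline T$, and on every completion obtained from it by repeatedly blowing up crossing points of the boundary, the polar divisor of an element of $L_m(T)$ has multiplicity at most $m$ at each point that is not a crossing point. By \ref{p:blowup} below, no valuation centered at such a point belongs to $\mathcal V(T)$. So every element of $\mathcal V(T)$ is a boundary component of one of these countably many completions, and $\mathcal V(T)$ is countable.

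Suppose that $T\simeq T_\Delta$. The valuations $\nu_\mu={\rm ord}_{C_\mu}$, $\mu\in\Delta$, belong to $\mathcal V(T)$, because $\omega^{\otimes m}/Q$ has a pole along $C_\mu$. This finite subset of $\mathcal V(T)$ determines the subring
\[
k[a,b]=\{f\in\OO(T)\ :\ \nu_\mu(f)\geq0\text{ for all }\mu\in\Delta\},
\]
together with its prime ideals $(F-\mu^{p^2})$. It therefore determines $F$ and the set $\{\mu^{p^2}\}_{\mu\in\Delta}$ up to an affine transformation. As $k$ is perfect, it determines $\Delta$ up to an affine transformation. Since $\mathcal V(T)$ has only countably many finite subsets, (b) follows.
\end{para}

\begin{para}\label{p:blowup}
We now prove $(*)$, starting with a standard observation. Let $\theta$ be a rational $m$-canonical form on a smooth surface, and suppose that its polar divisor $B$ has multiplicity at most $m$ at a point $o$. On the blow-up of $o$, the order of $\theta$ along the exceptional curve is at least $m-{\rm mult}_oB\geq0$. So the new polar divisor is the strict transform of $B$, and its multiplicities at the points over $o$ are again at most $m$. By induction, $\theta$ has no pole along any exceptional curve over $o$.
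\end{para}

\begin{para}\label{p:model}
Next we complete the fibers of $F:\A^2\to\A^1$. The formulas $b=e^p-F$ and $a=\sigma+e^r$ identify $\A^2$ with the surface
\[
\sigma^p=e+(e^p-F)^r-e^{rp}
\]
in the affine space with coordinates $(F,e,\sigma)$. Put $N=p(r-1)\geq3$. In terms of $\pi=e^{-1}$ and $\rho=\sigma\pi^{r-1}$, the equation becomes
\begin{equation}\label{eq:chart}
\rho^p=\pi^{N-1}+\frac{(1-F\pi^p)^r-1}{\pi^p},
\end{equation}
whose right hand side is a polynomial in $F$ and $\pi$. Gluing the two charts gives a surface $W^\circ$ which is finite over $\A^1\times\PP^1$ via $(F,e)$. In particular, $F:W^\circ\to\A^1$ is projective.

The complement of $\A^2$ in $W^\circ$ is the curve
\[
D=\{\pi=0,\ \rho^p=-rF\}.
\]
Since $r\neq0$ in $k$, the surface $W^\circ$ is smooth, and $\pi,\rho$ are \'etale coordinates along $D$. Each fiber of $F$ is smooth in $\A^2$ and has intersection number $p$ with $D$. So it is a reduced curve, of multiplicity at most $p$ at every point. The functions $a$ and $b$ have poles of order $r$ and $p$ along $D$.

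The key point is that $\omega$ has no pole along $D$. Differentiating \eqref{eq:chart}, and using that $p$ divides $N$, we get
\[
r(1-F\pi^p)^{r-1}\,dF=-\pi^{N-2}\,d\pi.
\]
On the other hand, $dF=-db$, and $d\sigma-da$ is a multiple of $db$. Since $dF\wedge d\pi=0$, we obtain near $D$
\[
\omega=dF\wedge d\sigma=\pi^{1-r}\,dF\wedge d\rho
=-\frac{\pi^{(p-1)(r-1)-2}}{r(1-F\pi^p)^{r-1}}\;d\pi\wedge d\rho.
\]
As $(p-1)(r-1)\geq2$, the form $\omega$ is regular on all of $W^\circ$.
\end{para}

\begin{para}\label{p:forms}
Choose a smooth projective completion $W$ of $W^\circ$ on which $F$ extends to a morphism $W\to\PP^1$ and the closure $\overline D$ of $D$ is smooth. Since $W^\circ$ is proper over $\A^1$, we have $W\setminus W^\circ=F^{-1}(\infty)$. The function $F$ has a pole along each component of this fiber. So there is an integer $d_0\geq3$ such that none of the three forms $F^{-d_0}g\,\omega^{\otimes m}$, $g\in\{1,a,b\}$, has a pole along any of these components. Note that $W$ and $d_0$ do not depend on $\Delta$.

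Let $\theta=gF^j\omega^{\otimes m}/Q$ be one of the forms in $(*)$. Since $Q$ is a polynomial of degree $|\Delta|\geq j+d_0$ in $F$, the form $\theta$ has no pole along the components of $F^{-1}(\infty)$. By \ref{p:model}, its polar divisor on $W$ is bounded by
\[
(p+r)\overline D+\sum_{\mu\in\Delta}F^{-1}(\mu^{p^2}).
\]
The fibers in this sum are pairwise disjoint, so this divisor has multiplicity at most $2p+r=m$ at every point of $W$.

Choose a completion $\overline T$ of $T=T_\Delta$ as in \ref{p:claim} such that $T\to\A^2$ extends to a morphism $\overline T\to W$. This morphism is birational, hence a sequence of blow-ups of points. By \ref{p:blowup}, all the poles of $\theta$ on $\overline T$ have order at most $m$. By \ref{p:surface}, $\theta$ is regular on $T$. Therefore $\theta\in L_m(T)$. This proves $(*)$ and completes the proof of the Theorem. \qed
\end{para}

\begin{rem}\label{rem:explicit}
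For $\Delta=\{0\}$, the arguments of \ref{p:line}, \ref{p:rect} and Lemma \ref{lem:A4} work over $\mathbb F_p$, and $h$ can be taken to be a scalar multiple of $\sigma$. After rescaling $v$ and $w$, we find that
\[
\bigl\{\,uv+(a^{p^2}-b^{rp}-b)\,w=a-(a^p-b^r)^r\,\bigr\}\simeq\A^4_{\mathbb F_p}.
\]
Although $(*)$ does not cover this case, the $\Gm$-action on this fourfold is not stably linearizable over any field of characteristic $p$, and neither is its restriction to any nontrivial closed subgroup.

To see this, we may assume that $k$ is algebraically closed and use two theorems of Russell. The first \cite{Ru81} says that an affine surface $T$ with $T\times\A^n\simeq\A^{n+2}$ is isomorphic to $\A^2$. The second \cite[Theorem 2.3]{Ru76}, due to Sathaye in characteristic zero, says that if $f,h\in k[a,b]$, $f\neq0$, and $k[a,b,w]/(fw-h)$ is a polynomial ring in two variables, then $f$ is a polynomial in a coordinate of $k[a,b]$. If the action were stably linearizable, the fixed locus $\{Fw=\sigma\}$ would thus be a plane, and the irreducible polynomial $F$ would be a coordinate. This contradicts \ref{p:line}.
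\end{rem}

\begin{rem}\label{rem:complement}
Placing the lines at different heights gives another consequence. \emph{For every nonempty finite set $\Theta\subset k$, there is a smooth morphism $\A^4\to\A^1$ which is a trivial $\A^3$-bundle over $\A^1\setminus\Theta$ and whose fibers over $\Theta$ are irreducible and not stably isomorphic to $\A^3$.}

Indeed, choose pairwise disjoint sets $\Delta_t\subset k$, $t\in\Theta$, of cardinality $d_0$. Apply \ref{p:rect} to their union, with $t_\mu=t$ for $\mu\in\Delta_t$. The ideal $I$ is generated by $g_1=\prod_{t\in\Theta}(u-t)$ and by any $g_2\in R$ congruent to $Q_{\Delta_t}$ modulo $u-t$ for all $t\in\Theta$. Lemma \ref{lem:A4} gives $h$ such that $\{g_1v+g_2w=h\}\simeq\A^4$. The function $u$ on this fourfold is a trivial bundle over $\A^1\setminus\Theta$, with fiber coordinates $a,b,w$. Its fiber over $t\in\Theta$ is the smooth threefold $T_{\Delta_t}\times\A^1$, which is not stably an affine space by \ref{p:stable}.

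For $\Theta=\{0\}$, this is a counter-example to the Complement Problem of \cite{Kr} in which both hypersurfaces are smooth and one of them is a hyperplane (see \cite{Po,BFH} for earlier counter-examples). In contrast, a polynomial on $\A^3_{\mathbb C}$ whose general fibers are planes is a coordinate \cite{Ka}. The two non-coordinates on $\A^4_{\mathbb C}$ found recently behave differently from ours: the one in \cite{OAI2} has a singular fiber, and all the fibers of the one in \cite{OAI3} are isomorphic to $\A^3$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AM} S. S. Abhyankar and T. T. Moh, \emph{Embeddings of the line in the plane}, J. Reine Angew. Math. \textbf{276} (1975), 148--166.

\bibitem{As94} T. Asanuma, \emph{Non-linearizable algebraic group actions on $\A^n$}, J. Algebra \textbf{166} (1994), 72--79.

\bibitem{As99} T. Asanuma, \emph{Non-linearizable algebraic $k^*$-actions on affine spaces}, Invent. Math. \textbf{138} (1999), 281--306.

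\bibitem{ADWW} A. Asok, A. Dubouloz, M. Wendt and T. Wittich, \emph{On biregular cancellation: reconsidering the theorem economy}, arXiv:2612.13509.

\bibitem{Ax} J. Ax, \emph{Injective endomorphisms of varieties and schemes}, Pacific J. Math. \textbf{31} (1969), 1--7.

\bibitem{BH} H. Bass and W. Haboush, \emph{Some equivariant $K$-theory of affine algebraic group actions}, Comm. Algebra \textbf{15} (1987), 181--217.

\bibitem{BB} A. Bia{\l}ynicki-Birula, \emph{Remarks on the action of an algebraic torus on $k^n$, I and II}, Bull. Acad. Polon. Sci. \textbf{14} (1966), 177--181, and \textbf{15} (1967), 123--125.

\bibitem{BFH} J. Blanc, J.-P. Furter and M. Hemmig, \emph{Exceptional isomorphisms between complements of affine plane curves}, arXiv:1609.06682.

\bibitem{Dan} W. Danielewski, \emph{On a cancellation problem and automorphism groups of affine algebraic varieties}, preprint, Warsaw, 1989.

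\bibitem{DF} A. Dubouloz and D. R. Finston, \emph{On exotic affine $3$-spheres}, J. Algebraic Geom. \textbf{23} (2014), 445--469.

\bibitem{Gu} N. Gupta, \emph{On the cancellation problem for the affine space $\A^3$ in characteristic $p$}, Invent. Math. \textbf{195} (2014), 279--288.

\bibitem{IF} S. Iitaka and T. Fujita, \emph{Cancellation theorem for algebraic varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{24} (1977), 123--127.

\bibitem{Ka} S. Kaliman, \emph{Polynomials with general $\mathbb C^2$-fibers are variables}, Pacific J. Math. \textbf{203} (2002), 161--190.

\bibitem{KKMR} S. Kaliman, M. Koras, L. Makar-Limanov and P. Russell, \emph{$\mathbb C^*$-actions on $\mathbb C^3$ are linearizable}, Electron. Res. Announc. Amer. Math. Soc. \textbf{3} (1997), 63--71.

\bibitem{KZ} S. Kaliman and M. Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups \textbf{4} (1999), 53--95.

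\bibitem{Kam79} T. Kambayashi, \emph{Automorphism group of a polynomial ring and algebraic group action on an affine space}, J. Algebra \textbf{60} (1979), 439--451.

\bibitem{Kam80} T. Kambayashi, \emph{On Fujita's strong cancellation theorem for the affine plane}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{27} (1980), 535--548.

\bibitem{Kr} H. Kraft, \emph{Challenging problems on affine $n$-space}, S\'eminaire Bourbaki, Exp. 802, Ast\'erisque \textbf{237} (1996), 295--317.

\bibitem{Na} M. Nagata, \emph{A theorem of Gutwirth}, J. Math. Kyoto Univ. \textbf{11} (1971), 149--154.

\bibitem{OAI1} OpenAI, \emph{An explicit failure of complex affine-space cancellation}, preprint, 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI, \emph{An explicit noncoordinate polynomial with affine three-space zero fibre}, preprint, 2026, github.com/openai/math.

\bibitem{OAI3} OpenAI, \emph{A stable coordinate that is not a coordinate in four variables}, preprint, 2026, github.com/openai/math.

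\bibitem{Po} P.-M. Poloni, \emph{Counterexamples to the Complement Problem}, arXiv:1605.05169.

\bibitem{Ru76} P. Russell, \emph{Simple birational extensions of two dimensional affine rational domains}, Compositio Math. \textbf{33} (1976), 197--208.

\bibitem{Ru81} P. Russell, \emph{On affine-ruled rational surfaces}, Math. Ann. \textbf{255} (1981), 287--302.

\bibitem{Sch} G. W. Schwarz, \emph{Exotic algebraic group actions}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{309} (1989), 89--94.

\bibitem{Se} B. Segre, \emph{Corrispondenze di M\"obius e trasformazioni cremoniane intere}, Atti Accad. Sci. Torino Cl. Sci. Fis. Mat. Nat. \textbf{91} (1956/57), 3--19.

\end{thebibliography}

\end{document}
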